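\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\act}{\!\curvearrowright\!}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\Cg}{C^*_{\mathrm{germ}}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rist}{Rist}
\DeclareMathOperator{\Alt}{Alt}
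\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}

\title{Germinal representations and ideals of group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G\act X$ be the alternating full group of a minimal action on the Cantor set, or Thompson's group $T$ acting on the circle. We prove that every unitary representation of $\G$ either weakly contains the regular representation, or comes from germinal representations on spaces of finite subsets of $X$. As applications, we find all ideals of the $C^*$-algebras of the simple amenable groups of Juschenko and Monod, all simple quotients of the full $C^*$-algebras of Thompson's groups $T$ and $V$, and all extreme traces of alternating full groups of free minimal actions. We also show that $C^*_{\la_{T/F}}(T)$ is nuclear, which answers a question of Kalantar and Scarparo.
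\end{abstract}

\maketitle

\section{Introduction}

Boundary theory now tells us, in many situations, whether the $C^*$-algebra attached to a given action or representation is simple (see, e.g., \cite{KK}, \cite{LM18}, \cite{KS1}, \cite{KS2}, \cite{BK}). Here we fix the group $\G$ and ask for \emph{all} simple $C^*$-algebras generated by its unitary representations and, more generally, for the ideals of the full group $C^*$-algebra $C^*(\G)$.

Natural candidates come from the following notion, due to Kalantar and Scarparo.

\begin{definition}[\cite{KS1}, \cite{KS2}]
A nondegenerate covariant representation $(\pi,\rho)$ of a locally compact $\G$-space $Y$ is \emph{germinal} if $\pi(g)\rho(f)=\rho(f)$ whenever $g\in\G$ fixes the support of $f\in C_0(Y)$ pointwise. We write $\Cg(\G,Y)$ for the quotient of the full crossed product $C_0(Y)\rtimes\G$ by these relations.
\end{definition}

For minimal $Y$, it is shown in \cite{KS2} that this algebra has a unique boundary map, and hence a unique maximal ideal. We will see that, for a large class of groups, germinal representations account for every unitary representation which does not weakly contain the regular representation $\la_\G$.

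The first step holds in great generality. A faithful action is \emph{micro-supported} if each non-empty open set supports a non-trivial element of the group.

\begin{theorem*}[Theorem~\ref{thm:reg}]
Suppose that $\G$ has a micro-supported action on a Hausdorff space. Then a unitary representation of $\G$ weakly contains $\la_\G$ if and only if it is injective on $\C\G$.
\end{theorem*}

Our main result describes the remaining representations. Let $X^{(n)}$ be the space of $n$-element subsets of $X$. In our examples it is minimal but, for $n\geq2$, not compact, so the locally compact setting of \cite{KS2} is the one we need.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $\G\act X$ be the alternating full group of a minimal action of a countable group on the Cantor set, or Thompson's group $T$ acting on the circle. There are ideals $C^*(\G)=I_0\supset I_1\supset I_2\supset\cdots$ with the following properties.
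\begin{enumerate}
\item[(i)] An ideal of $C^*(\G)$ contains some $I_n$ if and only if it is not contained in $\ker\la_\G$.
\item[(ii)] The algebra $I_n/I_{n+1}$ is Morita equivalent to $\Cg(\G,X^{(n)})$.
\item[(iii)] A unitary representation of $\G$ fails to weakly contain $\la_\G$ if and only if it is contained in a finite direct sum of germinal representations of the spaces $X^{(n)}$.
\end{enumerate}
\end{theorem*}

No freeness, amenability or comparison is assumed. Under mild hypotheses one gets a complete list.

\begin{theorem*}[Theorem~\ref{thm:list} and Corollary~\ref{cor:chain}]
Let $\G\act X$ be the alternating full group of a minimal Cantor action whose groupoid of germs is Hausdorff and amenable, and let $\sigma=\la_{\G/\G_x}$ for some $x\in X$. Then every unitary representation of $\G$ either weakly contains $\la_\G$, or is weakly equivalent to $\sigma^{\otimes n}$ or to $\sigma^{\otimes n}\oplus1_\G$ for some $n\geq0$. If moreover $\G$ is amenable, then the $I_n$ are the only non-zero ideals of $C^*(\G)$.
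\end{theorem*}

The last statement applies to the finitely generated simple amenable groups of Juschenko and Monod \cite{JM}. Up to weak equivalence, their unitary representations thus form a single chain
\[
1_\G\prec\sigma\prec\sigma^{\otimes2}\prec\cdots\prec\la_\G .
\]
For non-amenable $\G$ we do not classify the ideals contained in $\ker\la_\G$. This does not affect the maximal ideals, of which there are always at most three (Corollary~\ref{cor:three}). For Thompson's groups $F\leq T\leq V$ the outcome is as follows.

\begin{theorem*}[Theorem~\ref{thm:thompson}]
The simple quotients of $C^*(V)$ are $\C$, the Cuntz algebra $\mathcal O_2$, and $C^*_r(V)$. The simple quotients of $C^*(T)$ are $\C$, $C^*_{\la_{T/F}}(T)$ and, if $F$ is non-amenable, $C^*_r(T)$. Furthermore, $C^*_{\la_{T/F}}(T)$ is a Kirchberg algebra.
\end{theorem*}

The algebra $C^*_{\la_{T/F}}(T)$ was shown to be simple and traceless in \cite{KS1}. Flores and Gondek \cite{FG} recently proved that it is purely infinite, and left open the other part of the question of Kalantar and Scarparo, namely nuclearity.

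The same circle of ideas determines the traces.

\begin{theorem*}[Theorem~\ref{thm:traces}]
Let $\G$ be the alternating full group of a free minimal action $G\act X$ on the Cantor set. The extreme tracial states on $C^*(\G)$ are the canonical trace and the traces $g\mapsto\mu_1(X^g)\cdots\mu_n(X^g)$, where $n\geq0$ and the $\mu_i$ are ergodic $G$-invariant probability measures.
\end{theorem*}

These results are operator-algebraic counterparts of rigidity theorems for subgroups. Le Boudec and Matte Bon related confined subgroups of micro-supported groups to rigid stabilizers (\cite{LM18}, \cite{LM23}), Matte Bon \cite{MB} showed that confined subgroups of full groups are governed by finite subsets of $X$, and Zheng \cite{Zhe} treated invariant random subgroups. Those theorems suggested the form of ours, but are not used in the proofs. For higher rank lattices, a dichotomy involving weak containment of $\la_\G$ was obtained by Boutonnet and Houdayer \cite{BH}, by unrelated methods.

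The image of $C^*(\G)$ in the $C^*$-algebra of the groupoid of germs, which corresponds to $n=1$ above, was studied by Haagerup and Olesen \cite{HO} and by Brix and Scarparo \cite{BS}. Ideals in group rings of locally finite limits of alternating groups were studied by Zalesski\u{\i} \cite{Zal}. Representations on configuration spaces are classical for diffeomorphism groups \cite{VGG}. The formula for traces is due to Dudko and Medynets for full groups of simple Bratteli diagrams with finitely many ergodic measures \cite{DM13}; they also found the traces of the Higman--Thompson groups \cite{DM14}.

Section 2 contains the preliminaries. In Section 3, we prove the criterion for weak containment of $\la_\G$ and define the degree of a representation. Section 4 describes the representations of finite degree. The applications to ideals are in Section 5, where we also answer a question of Grigorchuk, Musat and R\o rdam \cite{GMR} on just-infinite $C^*$-algebras. Traces are the subject of Section 6.

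\section{Preliminaries}

\subsection{Topological dynamics}
Groups are discrete and spaces are Hausdorff. For an action $\G\act X$, we write $X^g$ for the fixed set of $g$, $\G_x$ for the stabilizer of $x$, and $\G_x^0$ for the group of elements which are the identity near $x$. The point $x$ is \emph{regular} if $\G_x=\G_x^0$. If $\G$ is countable and $X$ is locally compact, regular points are dense by Baire's theorem.

The \emph{rigid stabilizer} $\Rist(U)$ of an open set $U$ consists of the elements fixing $X\setminus U$ pointwise. Rigid stabilizers of disjoint sets commute when the action is faithful. If the action is micro-supported, then $X$ has no isolated points and $\Rist(U)$ is non-abelian for $U\neq\emptyset$. Indeed, a non-trivial $g\in\Rist(U)$ moves some non-empty open $O\subset U$ off itself, and then commutes with no non-trivial element of $\Rist(O)$.

Let $X$ be compact, metrizable and without isolated points. For pairwise disjoint $U_1,\dots,U_n\subset X$, the \emph{box} $[U_1,\dots,U_n]\subset X^{(n)}$ consists of the sets having one point in each $U_i$. We identify it with $U_1\times\cdots\times U_n$. Open boxes form a basis for a locally compact topology on $X^{(n)}$. The space $X^{(0)}$ is a point. Moving one point of $Q\in X^{(n)}$ at a time, one sees that $\G_Q^0=\bigcap_{x\in Q}\G_x^0$.

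\subsection{Covariant representations}
Ideals of $C^*$-algebras are closed and two-sided, and $\prec$ denotes weak containment. Let $Y$ be a second countable locally compact $\G$-space. A nondegenerate covariant representation $(\pi,\rho)$, with spectral measure $E$, is germinal exactly when each $\pi(g)$ is the identity on the range of $E(\interior Y^g)$. We then also call $\pi$ a germinal representation of $Y$. Koopman representations are germinal. So is $(\la_{\G/\G_y},\rho_y)$, where $\rho_y$ is the representation of $C_0(Y)$ on $\ell^2(\G y)$ by multiplication.

\begin{theorem}[{\cite[Proposition 4.2, Theorems 4.8 and 5.6]{KS2}}]\label{thm:KS}
If $\G$ is countable and $Y$ is minimal, then $\Cg(\G,Y)$ has a largest proper ideal. It is the kernel of $\la_{\G/\G_y}\times\rho_y$, for any $y\in Y$ such that $\G_y/\G_y^0$ is amenable.
\end{theorem}

Two nondegenerate representations with the same kernel also have the same kernel in the multiplier algebra. Hence germinal representations with the same kernel in $\Cg(\G,Y)$ are weakly equivalent as representations of $\G$.

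Suppose that $Y$ is totally disconnected and that $Z\subset Y$ is compact and open. Consider the homeomorphisms $s$ between clopen subsets of $Z$ which are locally given by elements of $\G$. Let $\cB(Z)$ be the universal $C^*$-algebra generated by elements $u_s$ with
\[
u_su_t=u_{st},\qquad u_s^*=u_{s^{-1}},\qquad u_{s\sqcup t}=u_s+u_t ,
\]
the last relation being imposed when $s$ and $t$ have disjoint domains and disjoint ranges.

\begin{lemma}\label{lem:corner}
If $Y$ is minimal and $Z\neq\emptyset$, then $u_{g|_W}\mapsto g\one_W$ defines an isomorphism from $\cB(Z)$ onto the full corner $\one_Z\Cg(\G,Y)\one_Z$.
\end{lemma}

\begin{proof}
The map is well defined by germinality, and it is clearly onto. Write $Y=\bigsqcup_{j\geq0}g_jZ_j$ with $Z_j\subset Z$ clopen, $Z_0=Z$ and $g_0=e$. In particular, the corner is full. A unital representation of $\cB(Z)$ on $\cH$ gives a representation of $C(Z)$. On $\bigoplus_j\one_{Z_j}\cH$, let $f\in C_0(Y)$ act diagonally by the functions $f\circ g_j$. Let $g\in\G$ act by the row and column finite matrix $(u_{s_{ij}})$, where $s_{ij}$ is the restriction of $g_i^{-1}gg_j$ to $\{y\in Z_j:gg_jy\in g_iZ_i\}$. This is a germinal representation whose compression by $\one_Z$ is the given one. Injectivity follows.
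\end{proof}

\subsection{Full groups}
Let $G\act X$ be a minimal action of a countable group on the Cantor set. A \emph{tower} of height $d$ consists of disjoint non-empty clopen sets $W_1,\dots,W_d$, its \emph{levels}, together with homeomorphisms $W_1\to W_i$ which are locally given by elements of $G$. Permuting the levels gives an action of $\Alt(d)$ on $X$ which is trivial outside the tower. A clopen subset of a level determines a \emph{subtower}, and a clopen partition of a level splits each element of $\Alt(d)$ as a commuting product of its restrictions to subtowers.

For $U\subset X$ open, let $\G(U)$ be the group generated by the alternating groups of the towers contained in $U$. The group $\G:=\G(X)$ is the \emph{alternating full group} of the action. It is countable. By a theorem of Nekrashevych \cite{Nek}, $\G(U)$ is simple when $U$ is non-empty and clopen. Taking increasing unions, the same holds for every non-empty open $U$.

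Every orbit meets every non-empty open set in infinitely many points. Therefore, after passing to a small subtower through a given point, we can add to a tower any number of levels inside a prescribed non-empty open set. We use this without further comment.

\begin{lemma}\label{lem:full}
The alternating full group has the following properties.
\begin{enumerate}
\item[(i)] If $x_1,\dots,x_m\in X$ are distinct and $g_1,\dots,g_m\in G$ are such that the points $g_ix_i$ are distinct, then some $g\in\G$ agrees with $g_i$ near $x_i$ for every $i$. In particular, $\G\act X^{(n)}$ is minimal.
\item[(ii)] If the open sets $U$ and $U'$ intersect, then $\G(U)$ and $\G(U')$ generate $\G(U\cup U')$.
\item[(iii)] For every finite $Q\subset X$, we have $\G_Q^0=\G(X\setminus Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Choose $k_i\in G$ so that the points $k_ix_i$ are distinct from each other and from all $x_j$ and $g_jx_j$. One product of disjoint $3$-cycles agrees with $k_i$ near $x_i$, and another agrees with $g_ik_i^{-1}$ near $k_ix_i$. Compose the two.

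(ii). A $3$-cycle of a tower in $U\cup U'$ splits into $3$-cycles whose levels each lie in $U$ or in $U'$, and whose towers admit two more levels in $U\cap U'$. It remains to note that $\Alt(5)$ is generated by the cycles $(i\,4\,5)$, $i=1,2,3$.

(iii). Let $Y$ be open and let $z\in Y$ be regular for $G$. Put $N=\G(Y\setminus\{z\})$, and let $\mathcal A$ be the union of the alternating groups of the towers in $Y$ which contain $z$. This set is normalized by $N$. Since $z$ is regular, two such towers have subtowers through $z$ which are parts of one tower. The complementary subtowers contribute elements of $N$, so $\mathcal A\mathcal A\subset N\mathcal AN=N\mathcal A$. It follows that $\G(Y)=N\mathcal A$. An element of $\mathcal A$ which fixes $z$ is an even permutation of the levels not containing $z$. Hence the stabilizer of $z$ in $\G(Y)$ is $N$.

Now let $y\in Y$ be arbitrary, and let $g\in\G(Y)$ be the identity on an open set $O$ with $y\in O\subset Y$. Using a regular point of $O$, we get a non-empty clopen $W\subset O$ with $g\in\G(Y\setminus W)$. Take $k\in\G(O)$ with $y\in kW$. Then $g=kgk^{-1}\in\G(Y\setminus\{y\})$. The claim follows by induction on $|Q|$.
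\end{proof}

\subsection{Thompson's group $T$}
For $\G=T$ and $X=\R/\Z$, let $\G(U)$ be the group of those $g$ for which the closure of $X\setminus X^g$ lies in the open set $U$. We refer to \cite[Sections 4 and 5]{CFP} for the following facts. The group $T$ is simple, $T_0=F$, and $T_0/T_0^0\simeq\Z^2$. If $U$ is an open arc, then $\G(U)$ is an increasing union of copies of $[F,F]$, hence simple, and it is transitive on increasing $m$-tuples of dyadic points of $U$ for each $m$. In particular, $T\act X^{(n)}$ is minimal. The equality $\G_Q^0=\G(X\setminus Q)$ holds by definition.

\begin{lemma}\label{lem:frag}
For $\G=T$ and any family of open sets $U_i$, the groups $\G(U_i)$ generate $\G(\bigcup_iU_i)$.
\end{lemma}

\begin{proof}
Consider arcs $U=(a,c)$ and $U'=(b,d)$ with $a<b<c<d\leq a+1$. Each compact subset of $U\cup U'$ is moved into $U$ by an element of $\G(U')$, which proves the claim for this pair. By induction and compactness, the $\G(U_i)$ generate $\G(W)$ for every open arc $W\subset\bigcup_iU_i$. This suffices if $\bigcup_iU_i\neq X$. Otherwise, use that $T$ is simple.
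\end{proof}

\section{Weak containment of the regular representation}

The following proof uses characters of abelian subgroups to make a state vanish at prescribed group elements. A related use of abelian subgroups appears in Ozawa's proof that the group algebra of the lamplighter group has a unique $C^*$-norm; see \cite{Sca}.

\begin{theorem}\label{thm:reg}
Let $\G\act X$ be micro-supported and let $\pi$ be a unitary representation of $\G$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\la_\G\prec\pi$.
\item[(ii)] The representation $\pi$ is injective on $\C\G$.
\item[(iii)] For all pairwise disjoint non-empty open sets $U_1,\dots,U_m$, there are elements $h_j\in[\Rist(U_j),\Rist(U_j)]$ with $\pi\big((1-h_1)\cdots(1-h_m)\big)\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i)$\implies$(ii) is clear. For (ii)$\implies$(iii), take any non-trivial $h_j$.

(iii)$\implies$(i). Let $g_1,\dots,g_m\in\G\setminus\{e\}$. We will find a state on $C^*_\pi(\G)$ which vanishes at every $\pi(g_j)$. By compactness, the canonical trace then factors through $C^*_\pi(\G)$, and (i) follows.

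As $X$ has no isolated points, there are non-empty open sets $U_j$ such that the $2m$ sets $U_j$, $g_jU_j$ are pairwise disjoint. Let $L$ be the group generated by their rigid stabilizers. Take $h_j$ as in (iii), and an irreducible representation $\sigma\prec\pi|_L$ which does not annihilate $\prod_j(1-h_j)$. Then $\sigma(h_j)\neq1$, so there is $k_j\in\Rist(U_j)$ for which $\sigma(k_j)$ is not a scalar. Put $l_j=g_jk_jg_j^{-1}\in\Rist(g_jU_j)$. Choose $\beta_j$ in the spectrum of $\sigma(l_j)$, and then $\alpha_j\neq\beta_j$ in the spectrum of $\sigma(k_j)$.

By irreducibility, the $2m$ rigid stabilizers generate commuting factors under $\sigma$. A product of non-zero elements, one from each of these factors, is non-zero. Thus the joint spectrum of the unitaries $\sigma(k_j)$, $\sigma(l_j)$ is the product of their spectra. Consequently, there is a state $\varphi$ on $C^*_\pi(\G)$ with $\varphi(\pi(k_j))=\alpha_j$ and $\varphi(\pi(l_j))=\beta_j$ for all $j$. These unitaries are in the multiplicative domain of $\varphi$, whence
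\[
\alpha_j\varphi(\pi(g_j))=\varphi(\pi(g_jk_j))=\varphi(\pi(l_jg_j))=\beta_j\varphi(\pi(g_j)).
\]
So $\varphi(\pi(g_j))=0$.
\end{proof}

\begin{corollary}
If an amenable group $\G$ has a micro-supported action, then $\C\G$ has a unique $C^*$-norm.
\end{corollary}

\subsection*{The degree of a representation}
From now on, unless otherwise stated, $\G\act X$ is either an alternating full group or Thompson's group $T$, as in Section 2.

Let $\omega(U)$ be the span of $\{1-h:h\in\G(U)\}$ in $\C\G$. Given a unitary representation $\pi$ on $\cH$, let $P_U$ be the projection onto the $\G(U)$-invariant vectors, and $q_U:=1-P_U$. The range of $q_U$ is the closed span of $\pi(\omega(U))\cH$. The projections attached to disjoint sets commute.

\begin{definition}
Let $I_0=C^*(\G)$. For $n\geq1$, let $I_n$ be the ideal generated by the products $\omega(U_1)\cdots\omega(U_n)$, where $U_1,\dots,U_n$ are pairwise disjoint open sets. The \emph{degree} $\deg\pi$ of a non-zero representation $\pi$ is the least $n$ with $\pi(I_{n+1})=0$, or $\infty$ if there is none.
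\end{definition}

Thus $\pi(I_n)=0$ means that $q_{U_1}\cdots q_{U_n}=0$ for all disjoint open sets $U_1,\dots,U_n$.

\begin{lemma}\label{lem:move}
If $q_{U_1}\cdots q_{U_n}=0$ for one family of pairwise disjoint non-empty open sets, then $\pi(I_n)=0$.
\end{lemma}

\begin{proof}
Let $W_1,\dots,W_n$ be another such family. For $\G=T$, each $q_{W_i}$ is the supremum of the projections attached to the components of $W_i$, so we may take the $W_i$ connected. Then $\G(W_i)$ is simple in all cases. The hypothesis survives translating and shrinking the family $(U_i)$. By minimality of $X^{(n)}$, we may therefore assume $U_i\subset W_i$.

The range of $r=q_{U_2}\cdots q_{U_n}$ is $\G(W_1)$-invariant, and $\G(U_1)$ acts trivially on it. By simplicity so does $\G(W_1)$, that is, $q_{W_1}r=0$. Repeat this for the other indices.
\end{proof}

\begin{corollary}\label{cor:deg}
We have $\la_\G\prec\pi$ if and only if $\deg\pi=\infty$.
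\end{corollary}

\begin{proof}
Each $I_n$ contains non-zero elements of $\C\G$, which gives one direction. The groups $\G(U)$ are perfect subgroups of $\Rist(U)$. So if $\deg\pi=\infty$, Lemma~\ref{lem:move} gives condition (iii) of Theorem~\ref{thm:reg}.
\end{proof}

\begin{proposition}\label{prop:loc}
If $1\leq k\leq\deg\pi<\infty$ and $Q\in X^{(k)}$ is regular, then $\la_{\G/\G_Q}\prec\pi$.
\end{proposition}

\begin{proof}
Let $n=\deg\pi$. Take a small neighborhood of each point of $Q$. Choose disjoint non-empty open sets $U_1,\dots,U_n$, each inside one of these neighborhoods, with at least one in each. By Lemma~\ref{lem:move}, there is a unit vector $\xi$ in the range of $q_{U_1}\cdots q_{U_n}$. Then $q_O\xi=0$ for every open $O$ disjoint from $\bigcup_iU_i$.

Fix $g\in\G$ and suppose the neighborhoods are small enough. If $g\in\G_Q=\G(X\setminus Q)$, then $g\in\G(O)$ for such an $O$, and $\pi(g)\xi=\xi$. If $g\notin\G_Q$, then some $gU_j$ is such an $O$. Since $\pi(g)\xi$ is in the range of $q_{gU_j}$, it is orthogonal to $\xi$. Hence the functions $\langle\pi(\cdot)\xi,\xi\rangle$ converge pointwise to $\one_{\G_Q}$ as the neighborhoods shrink.
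\end{proof}

\begin{corollary}\label{cor:three}
Let $x\in X$ be regular. Every non-zero unitary representation of $\G$ weakly contains $1_\G$, $\la_{\G/\G_x}$ or $\la_\G$. In particular, every maximal ideal of $C^*(\G)$ is the kernel of one of these three representations.
\end{corollary}

\section{Representations of finite degree}

Put $\cC_n:=\Cg(\G,X^{(n)})$, and let $\kappa_n\colon C^*(\G)\to M(\cC_n)$ be the canonical map into the multiplier algebra. In a germinal representation of $X^{(n)}$ with spectral measure $E$, we have
\begin{equation}\label{eq:supp}
q_U\leq e_U:=E(\{Q:Q\cap U\neq\emptyset\}),
\end{equation}
because elements of $\G(U)$ are the identity near each point outside $U$. It follows that $\kappa_n(I_{n+1})=0$. Each $h\in\G(U)$ lies in some $\G(O)$ with $\overline O\subset U$. So \eqref{eq:supp} also shows that each generator $a$ of $I_n$ satisfies $\kappa_n(a)=\kappa_n(a)f$ for some $f\in C_c(X^{(n)})$. Thus $\kappa_n$ induces a map $I_n/I_{n+1}\to\cC_n$. For $n=0$ both sides are $\C$.

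\begin{theorem}\label{thm:main}
Let $\G\act X$ be the alternating full group of a minimal action of a countable group on the Cantor set, or Thompson's group $T$ acting on the circle.
\begin{enumerate}
\item[(i)] An ideal of $C^*(\G)$ contains some $I_n$ if and only if it is not contained in $\ker\la_\G$.
\item[(ii)] The map $I_n/I_{n+1}\to\cC_n$ is injective, and these two algebras are Morita equivalent. In particular, $I_n/I_{n+1}$ has a unique maximal ideal.
\item[(iii)] A unitary representation of $\G$ fails to weakly contain $\la_\G$ if and only if it is contained in a finite direct sum of germinal representations of the spaces $X^{(n)}$.
\end{enumerate}
\end{theorem}

Item (i) restates Corollary~\ref{cor:deg}. Item (ii) follows from Theorem~\ref{thm:KS} and Propositions~\ref{prop:full} and~\ref{prop:circle} below. Let us deduce (iii) from it.

A finite sum of germinal representations has finite degree. Conversely, a representation $\pi$ of finite degree is the finite direct sum of its restrictions $\pi_n$ to the spaces $\cH_n=\overline{\pi(I_n)\cH}\ominus\overline{\pi(I_{n+1})\cH}$. Each $\pi_n$ gives a nondegenerate representation of the subalgebra $I_n/I_{n+1}$ of $\cC_n$. This is contained in the restriction of a nondegenerate representation of $\cC_n$ on a larger Hilbert space. There, $g\in\G$ sends $\pi_n(a)\xi$ to $\pi_n(ga)\xi$ for $a\in I_n$ and $\xi\in\cH_n$. So $\pi_n$ is contained in a germinal representation of $X^{(n)}$.

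\subsection*{Full groups}
Let $\G$ be an alternating full group. Fix $n\geq1$, and write $A=C^*(\G)/I_{n+1}$ and $\kappa=\kappa_n$. In $A$ we have
\begin{equation}\label{eq:zero}
\omega(U_1)\cdots\omega(U_{n+1})=0\qquad\text{for pairwise disjoint open sets }U_1,\dots,U_{n+1}.
\end{equation}
Let $\zeta$ be a primitive cube root of unity. To a $3$-cycle $b$ of a tower we associate the projection
\[
p(b)=\tfrac13(1+\zeta b+\zeta^2b^2).
\]
It belongs to $\omega(U)$, where $U$ is the union of the three levels moved by $b$.

Fix $n$ disjoint towers of height $5$ and a $3$-cycle $c_i$ of the $i$-th one. Let $S_i=V_i\sqcup c_iV_i\sqcup c_i^2V_i$ be the union of the levels moved by $c_i$. Put
\[
c=c_1\cdots c_n,\qquad S=S_1\cup\dots\cup S_n\neq X,\qquad Z=[V_1,\dots,V_n],
\]
and let $p=p(c_1)\cdots p(c_n)\in A$.

\begin{proposition}\label{prop:full}
The projection $p$ is full in $I_n/I_{n+1}$, the projection $\kappa(p)$ is full in $\cC_n$, and $\kappa$ maps $pAp$ isomorphically onto $\kappa(p)\cC_n\kappa(p)$. In particular, $\kappa$ is injective on $I_n/I_{n+1}$.
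\end{proposition}

\begin{proof}
\emph{Step 1: $p$ is full.} Suppose a representation annihilates $p$. Let $U_i$ be the union of the five levels of the $i$-th tower, and $r=p(c_2)\cdots p(c_n)$. As $c_1$ is conjugate to $c_1^{-1}$ in $\Alt(5)$, both $p(c_1)r$ and $p(c_1^{-1})r$ are annihilated. So $c_1$ acts trivially on the range of $r$. By simplicity of $\G(U_1)$, we get $q_{U_1}r=0$. Treating the other factors in turn gives $q_{U_1}\cdots q_{U_n}=0$, and the representation annihilates $I_n$ by Lemma~\ref{lem:move}.

\smallskip
\emph{Step 2: a homomorphism $\theta\colon\cB(Z)\to pAp$.} For a clopen set $W_i\subset V_i$, let $\widehat W_i=W_i\cup cW_i\cup c^2W_i$, and let $c_{W_i}$ be the restriction of $c_i$ to this subtower. For the box $W=[W_1,\dots,W_n]$, put
\[
\widehat W=\textstyle\bigcup_i\widehat W_i,\qquad p_W=p(c_{W_1})\cdots p(c_{W_n})\in A.
\]
Suppose $W_1=W_1'\sqcup W_1''$, and let $r=\prod_{i\geq2}p(c_{W_i})$. By \eqref{eq:zero}, $(1-c_{W_1'}^k)(1-c_{W_1''}^k)r=0$, that is,
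\[
c_{W_1}^kr=(c_{W_1'}^k+c_{W_1''}^k-1)r .
\]
Multiplying by $\zeta^k$ and summing over $k$ shows that $p_W$ is additive in $W_1$. Likewise it is additive in each $W_i$. Projections whose sum is a projection are orthogonal, so $p_Wp_{W'}=p_{W\cap W'}$.

Let $s$ be a homeomorphism between clopen subsets of $Z$ which is locally given by $\G$. Say that $g\in\G$ \emph{lifts} $s$ over a clopen box $W$ if $g$ agrees with $s$ on $W$ and $gc=cg$ on $\widehat W$. In this case $sW$ is a box and $gp_Wg^{-1}=p_{sW}$. By Lemma~\ref{lem:full}(i), applied to $3n$ points, $s$ lifts over a box around each point of its domain.

If $g$ and $g'$ both lift $s$ over $W$, then $g^{-1}g'$ is the identity on $\widehat W$. By Lemma~\ref{lem:full}(iii), each $Q\in W$ lies in a clopen box $W'\subset W$ with $g^{-1}g'\in\G(X\setminus\widehat{W'})$. Then $(1-g^{-1}g')p_{W'}=0$ by \eqref{eq:zero}. By compactness and additivity, $gp_W=g'p_W$.

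We may thus define $v_s=\sum_Wg_Wp_W$, where $W$ runs over a partition of the domain of $s$ into boxes and $g_W$ lifts $s$ over $W$. The result is independent of the choices. Products and inverses of lifts are lifts, so the $v_s$ satisfy the relations of $\cB(Z)$. Set $\theta(u_s)=v_s$.

\smallskip
\emph{Step 3: $\kappa\theta$ is an isomorphism onto $\kappa(p)\cC_n\kappa(p)$.} In this step we compute in $\cC_n$ and omit $\kappa$. The $3^n$ translates of $Z$ under $\langle c_1,\dots,c_n\rangle$ partition $[S_1,\dots,S_n]$, and $p$ is supported on this box by \eqref{eq:supp}. The group $\langle c_1,\dots,c_n\rangle$ acts on the range of $p$ by a character. Hence
\[
\one_Zp\one_Z=3^{-n}\one_Z,\qquad p=3^np\one_Zp .
\]
So $w=3^{n/2}p\one_Z$ satisfies $w^*w=\one_Z$ and $ww^*=p$. For a clopen box $W\subset Z$, \eqref{eq:supp} and germinality give $p_W\one_Z=p_W\one_W=p\one_W$. If $g$ lifts $s$ over $W$, it follows that
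\[
gp_Ww=3^{n/2}gp_W\one_W=3^{n/2}p_{sW}\one_{sW}g=wg\one_W .
\]
Therefore $\kappa\theta$ is the isomorphism of Lemma~\ref{lem:corner} followed by conjugation by $w$. In particular, $\kappa(p)$ is full.

\smallskip
\emph{Step 4: $\theta$ is onto.} We compute in $A$ again. Let $g\in\G$ and $Q=\{x_1,\dots,x_n\}\in Z$, with $x_i\in V_i$. By compactness and additivity, it suffices to show that $pgp_W$ is in the range of $\theta$ for all small clopen boxes $W$ containing $Q$.

We first reduce to the case in which, for each $i$, at most one of the three points $gc^kx_i$ is in $S$. Choose $3n$ disjoint towers of height $3$, with $3$-cycles $h_{ik}$, such that the first level of the tower of $h_{ik}$ contains $gc^kx_i$ and the other two lie outside $S$. Take $W$ so small that $gc^kW_i$ is contained in that first level. Let $O_i$ be the union of the towers of $h_{i0},h_{i1},h_{i2}$, and let $r_i=gp(c_{W_i})g^{-1}\in\omega(O_i)$. Then
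\[
gp_W=\prod_{i=1}^n\Big(\prod_{k=0}^2\big(h_{ik}+(1-h_{ik})\big)\,r_i\Big)\,g .
\]
Expand the product. A term which contains $(1-h_{ik})(1-h_{il})$ with $k\neq l$ vanishes by \eqref{eq:zero}, since for $j\neq i$ its $j$-th factor lies in $\omega(O_j)$. So $gp_W$ is a linear combination of elements $hgp_W$, where $h$ is a product of cycles $h_{ik}$ which includes at least two of them for each $i$. Right multiplication by $p_{W'}$ gives the same identity for all smaller boxes $W'$. Replacing $g$ by $hg$ completes the reduction.

Shrink $W$ so that each of the sets $gc^kW_i$ lies either outside $S$ or in a single level of some $S_j$. At most $n$ of them lie in $S$. If some $S_j$ contains none of them, then $pgp_W=0$ by \eqref{eq:zero}.

Otherwise, there is a permutation $i\mapsto i'$ such that exactly one level of the tower $g\widehat W_i$ lies in $S$, and it is a level of a subtower $\widehat{W'_{i'}}$ of $S_{i'}$. Let $W'=[W_1',\dots,W_n']$. By additivity and \eqref{eq:zero}, we have $pgp_W=p_{W'}gp_W$. The towers $g\widehat W_i$ and $\widehat{W'_{i'}}$ have exactly one level in common, so together they form a tower of height $5$. After shrinking $W$, and $W'$ with it, we extend these to $n$ disjoint towers of height $6$. Let $L_i\simeq\Alt(6)$ be their alternating groups.

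Choose $t_i\in L_i$ which takes $gc^kW_i$ to $c^kW'_{i'}$ for $k=0,1,2$, and put $t=t_1\cdots t_n$. Then $tg$ lifts a homeomorphism $s\colon W\to W'$. Writing $f_i=p(c_{W'_{i'}})\in\C L_i$, we obtain
\begin{equation}\label{eq:last}
pgp_W=p_{W'}t^{-1}p_{W'}v_s=\Big(\prod_{i=1}^nf_it_i^{-1}f_i\Big)v_s .
\end{equation}
Let $\mathfrak a_i$ be the ideal of $\C L_i$ generated by $(1-(123))(1-(456))$. On the triple of elements $e$, $(123)$, $(123)(456)$, the irreducible characters of $\Alt(6)$ take the values
\[
(1,1,1),\quad(5,2,-1),\quad(5,-1,2),\quad(8,-1,-1),\quad(9,0,0),\quad(10,1,1),
\]
the fourth occurring twice. So the generator of $\mathfrak a_i$ has trace $9$ in every irreducible representation other than the trivial and the standard one. In these two, $f_i$ has rank $0$ and $1$, respectively. Hence $f_it_i^{-1}f_i\in\C f_i+\mathfrak a_i$. By \eqref{eq:zero}, the terms involving some $\mathfrak a_i$ contribute nothing to \eqref{eq:last}. We conclude that $pgp_W\in\C v_s$.
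\end{proof}

\subsection*{Thompson's group $T$}
Here the spectral measure can be recovered from the projections $P_U$. The next lemma is valid for both families of groups, and will be used again in Section~\ref{sec:traces}. Let $\Cl(X)$ be the set of closed subsets of $X$, with the $\sigma$-algebra generated by the sets $\{C:C\cap U=\emptyset\}$ for $U$ open. Each $X^{(n)}$ is a measurable subset and inherits its Borel structure.

\begin{lemma}\label{lem:pvm}
Let $\pi$ be a representation of $\G$ such that $P_UP_{U'}=P_{U\cup U'}$ for all open sets $U,U'$. Then there is an equivariant spectral measure $E$ on $\Cl(X)$, with values in $\pi(\G)''$, such that $E(\{C:C\cap U=\emptyset\})=P_U$ for all open $U$. On the range of $E(X^{(n)})$, the pair $(\pi,E)$ is a germinal representation of $X^{(n)}$.
\end{lemma}

\begin{proof}
The $P_U$ commute. Fix a countable basis $\mathcal U$ of $X$, and let $\Omega$ be the spectrum of the unital $C^*$-algebra generated by $\{P_O:O\in\mathcal U\}$. For $\chi\in\Omega$, put
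\[
C_\chi=X\setminus\textstyle\bigcup\{O\in\mathcal U:\chi(P_O)=1\}.
\]
By compactness and the hypothesis, $C_\chi$ misses $U$ if and only if $\chi(P_O)=1$ for all $O\in\mathcal U$ with $\overline O\subset U$. The infimum of these $P_O$ is $P_U$. So we may take for $E$ the image of the spectral measure on $\Omega$ under $\chi\mapsto C_\chi$. It is determined by the $P_U$, hence equivariant.

If $g\in\G_Q^0=\G(X\setminus Q)$, then $g\in\G(U)$ for some open $U$ with $\overline U\cap Q=\emptyset$. The set of $Q'\in X^{(n)}$ which miss $U$ is a neighborhood of $Q$, and $\pi(g)$ is trivial on the corresponding spectral subspace. This proves germinality.
\end{proof}

\begin{proposition}\label{prop:circle}
Let $\G=T$. Every representation of finite degree $n$ is a direct sum of germinal representations of $X^{(0)},\dots,X^{(n)}$. Moreover, $\kappa_n\colon I_n/I_{n+1}\to\cC_n$ is an isomorphism.
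\end{proposition}

\begin{proof}
Let $\deg\pi=n$. We claim that $P_U$ and $P_{U'}$ commute for all open $U,U'$. By Lemma~\ref{lem:frag}, it suffices to consider arcs of length less than $1/2$. The claim is clear for disjoint or nested arcs, so let $U=(a,c)$ and $U'=(b,d)$ with $a<b<c<d$.

Choose $g_j\in\G(U)$ with $g_jb\leq b$ and such that $g_j\to a$ uniformly on compact subsets of $U$. Let $W$ be an open arc with $\overline W\subset U$. Every subsequence of $(g_jW)$ has a further subsequence of pairwise disjoint sets, and along the latter $\sum_jq_{g_jW}\leq n$. Hence $q_{g_jW}\to0$ strongly, and so $\pi(g_j)q_W=q_{g_jW}\pi(g_j)\to0$ weakly. Since $q_U=\sup_Wq_W$, it follows that $\pi(g_j)\to P_U$ weakly. As $g_jU'\supset U'$, each $\pi(g_j)$ maps the range of $P_{U'}$ into itself. So does $P_U$, which proves the claim.

By Lemma~\ref{lem:frag}, we now have $P_UP_{U'}=P_{U\cup U'}$, and Lemma~\ref{lem:pvm} applies. The measure $E$ is concentrated on sets with at most $n$ points, because $\deg\pi=n$. This proves the first assertion. Apply it to a faithful representation of $C^*(\G)/I_{n+1}$. The summands with fewer than $n$ points annihilate $I_n$, so $\kappa_n$ is injective on $I_n/I_{n+1}$.

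For surjectivity, it suffices to prove $C_0(X^{(n)})\subset\kappa_n(I_n)$ for $n\geq1$. We work in a faithful nondegenerate representation of $\cC_n$, with $e_U$ as in \eqref{eq:supp}. Let $W$ and $U$ be open arcs with $\overline W\subset U$. Given $N$, take $g_1,\dots,g_N\in\G(U)$ such that the sets $g_jW$ are disjoint, and put $m=\frac1N\sum_jg_j$. Since $\sum_je_{g_jW}\leq n$,
\[
\|me_W\|=\tfrac1N\Big\|\sum_je_{g_jW}g_j\Big\|\leq\sqrt{n/N}.
\]
Furthermore, $1-m=(1-m)e_U$, so
\begin{equation}\label{eq:avg}
1-m=e_W-me_W+(1-m)(e_U-e_W).
\end{equation}

Consider a tent function $f(x)=\max\{0,1-|x-x_0|/r\}$ with $r<1/2$, and put $\hat f(Q)=\max_{x\in Q}f(x)$. For $0\leq l\leq N$ let $U_l=\{f>\frac{N-l}{N+1}\}$. For $l\geq1$, choose $m_l$ as above for the pair $\overline{U_{l-1}}\subset U_l$. The projections $e_{U_l}-e_{U_{l-1}}$ are orthogonal, so \eqref{eq:avg} gives
\[
\Big\|\frac1N\sum_{l=1}^N(1-m_l)-\frac1N\sum_{l=1}^Ne_{U_{l-1}}\Big\|\leq\frac{\sqrt n+2}{\sqrt N}.
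\]
The second average converges in norm to $\hat f$. Thus $\hat f$ is in the closure of $\kappa_n(\omega(\{f>0\}))$. If $f_1,\dots,f_n$ are tent functions with disjoint supports, then $\hat f_1\cdots\hat f_n$ belongs to $C_c(X^{(n)})\cap\kappa_n(I_n)$. These products separate the points of $X^{(n)}$ and have no common zero, so the Stone--Weierstrass theorem finishes the proof.
\end{proof}

\section{Ideals and simple quotients}

\begin{theorem}\label{thm:list}
Let $\G$ be the alternating full group of a minimal Cantor action $G\act X$ whose groupoid of germs $\cG$ is Hausdorff and amenable. Let $x\in X$ and $\sigma=\la_{\G/\G_x}$.
\begin{enumerate}
\item[(i)] Each $I_n/I_{n+1}$ is simple and nuclear.
\item[(ii)] A representation of finite degree $n$ is weakly equivalent to $\sigma^{\otimes n}$ or to $\sigma^{\otimes n}\oplus1_\G$.
\item[(iii)] For $n\geq1$, we have $1_\G\prec\sigma^{\otimes n}$ if and only if $X$ carries an invariant probability measure.
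\end{enumerate}
\end{theorem}

\begin{proof}
(i). Let $Z$ be as in Proposition~\ref{prop:full}. The algebra $\cB(Z)$ is the full $C^*$-algebra of the groupoid of germs on $Z$ (see \cite{Exel}). By Lemma~\ref{lem:full}(i), this groupoid is the restriction of $\cG^n\rtimes\Sym(n)$ to $Z$. It is Hausdorff, amenable, minimal and effective, so its $C^*$-algebra is simple \cite[Theorem 5.1]{BCFS} and nuclear \cite[Section 5.6]{BO}. Both properties pass to $\cC_n$ and $I_n/I_{n+1}$ by Morita equivalence.

(ii). As $\cC_n$ is simple, all non-zero germinal representations of $X^{(n)}$ are weakly equivalent and have degree $n$. Let $\sigma_n$ be one of them. By Proposition~\ref{prop:loc}, $\sigma_k\prec\sigma_n$ for $1\leq k\leq n$. Sorting the tuples in $(\G x)^n$ by their number $k$ of distinct entries decomposes $\sigma^{\otimes n}$ into germinal representations of $X^{(k)}$, $1\leq k\leq n$. So $\sigma^{\otimes n}$ is weakly equivalent to $\sigma_n$.

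Let $\deg\pi=n$. If $n=0$, then $\pi$ is trivial. Otherwise, Proposition~\ref{prop:loc} and the proof of Theorem~\ref{thm:main}(iii) give $\sigma_n\prec\pi\prec\sigma_n\oplus1_\G$. The kernel of $\sigma_n\oplus1_\G$ has codimension at most one in that of $\sigma_n$, so $\ker\pi$ equals one of the two.

(iii). The groups $G$ and $\G$ have the same germs, hence the same invariant measures. The Koopman representation of such a measure is germinal and contains $1_\G$, so that $1_\G\prec\sigma_1\prec\sigma_n$. Conversely, if $1_\G\prec\sigma^{\otimes n}$, there is an invariant mean on $(\G x)^n$. Its first marginal gives an invariant probability measure on $X$.
\end{proof}

\begin{corollary}\label{cor:chain}
If in addition $\G$ is amenable, then the non-zero ideals of $C^*(\G)$ are precisely $I_0\supsetneq I_1\supsetneq I_2\supsetneq\cdots$.
\end{corollary}

\begin{proof}
Here $\ker\la_\G=0$ and there is an invariant measure. So a non-zero proper ideal is the kernel of a representation of finite degree $n$, and it is determined by $n$. The ideal $I_{n+1}$ is one such kernel.
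\end{proof}

\begin{example}
Let $\Z\act X$ be a Cantor minimal system. Then $\G$ is the commutator subgroup of its topological full group. It is amenable \cite{JM}, and it is finitely generated when the system is a subshift \cite{Mat}. Thus the ideals of $C^*(\G)=C^*_r(\G)$ form a chain, whose $n$-th subquotient is Morita equivalent to $(C(X)\rtimes\Z)^{\otimes n}\rtimes\Sym(n)$.
\end{example}

\begin{theorem}\label{thm:thompson}
The following hold for Thompson's groups.
\begin{enumerate}
\item[(i)] The algebra $C^*(V)$ has exactly three maximal ideals. The quotients are $\C$, $\mathcal O_2$ and $C^*_r(V)$.
\item[(ii)] The maximal ideals of $C^*(T)$ are $\ker1_T$, $\ker\la_{T/F}$ and, if and only if $F$ is non-amenable, $\ker\la_T$.
\item[(iii)] For every germinal representation $(\pi,\rho)$ of $(T,\R/\Z)$, the algebra $C^*_\pi(T)$ contains $\rho(C(\R/\Z))$ and is nuclear. In particular, $C^*_{\la_{T/F}}(T)$ is a Kirchberg algebra.
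\end{enumerate}
\end{theorem}

\begin{proof}
(i). The group $V$ is simple and is its own topological full group on the Cantor set, so it is an alternating full group. Its groupoid of germs is the Cuntz groupoid, so $\cC_1=\mathcal O_2$, and $V$ generates $\mathcal O_2$ by \cite{HO}. Moreover, $C^*_r(V)$ is simple \cite{LM18}. The three representations in Corollary~\ref{cor:three} therefore generate simple $C^*$-algebras. Their kernels are distinct, since their degrees are $0$, $1$ and $\infty$.

(iii). By Proposition~\ref{prop:circle}, $\kappa_1$ is onto $\cC_1$, which gives the first claim. To see that $\cC_1$ is nuclear, we check that the von Neumann algebra $M$ generated by any germinal representation $(\pi,E)$ is injective (see \cite[Section 9.3]{BO}). Let $D$ be the orbit of dyadic points. The projection $z=E(D)$ is central in $M$.

The projection $E(\{0\})$ has central support $z$. Its corner is generated by a representation of $T_0/T_0^0\simeq\Z^2$, hence is abelian. So $Mz$ is of type I.

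For a non-empty binary word $\alpha$, let $J_\alpha$ be the corresponding standard dyadic interval. Put $s_{\alpha,\beta}=\pi(g)E(J_\beta\setminus D)$, where $g\in T$ maps $J_\beta$ affinely onto $J_\alpha$. By germinality, this does not depend on $g$. The elements $s_{i0,0}+s_{i1,1}$, $i=0,1$, are isometries of $M(1-z)$ whose range projections add up to $1-z$. They generate all the $s_{\alpha,\beta}$, and hence $M(1-z)$. So $M(1-z)$ is generated by a representation of the nuclear algebra $\mathcal O_2$, and is injective.

Finally, $C^*_{\la_{T/F}}(T)$ is simple by Theorem~\ref{thm:KS}, and purely infinite by \cite[Theorem 1.6]{FG}.

(ii). By Theorem~\ref{thm:KS}, $\la_{T/F}$ is weakly equivalent to $\la_{T/T_x}$ for regular $x$. Now apply Corollary~\ref{cor:three} and the fact that $C^*_r(T)$ is simple if and only if $F$ is non-amenable (\cite{HO}, \cite{LM18}).
\end{proof}

\subsection*{Just-infinite $C^*$-algebras}
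An infinite group is \emph{just-infinite} if all its proper quotients are finite. An infinite-dimensional $C^*$-algebra is just-infinite if all its proper quotients are finite-dimensional. It was left open in \cite{GMR} whether the Koopman representation of the first Grigorchuk group generates a just-infinite $C^*$-algebra. The argument of Proposition~\ref{prop:loc} shows that it does.

\begin{proposition}
Let $\G$ be a countable amenable just-infinite group acting level-transitively on a locally finite rooted tree. Assume that the action on the boundary $X$ is micro-supported. If $\pi$ is the Koopman representation of the uniform measure on $X$, then $C^*_\pi(\G)$ is just-infinite.
\end{proposition}

\begin{proof}
For $U$ clopen and $h\in\Rist(U)$, the operator $1-\pi(h)$ is supported on $L^2(U)$. Using infinitely many disjoint sets $U$, we see that $C^*_\pi(\G)$ is infinite-dimensional. Let $\sigma\prec\pi$ generate an infinite-dimensional $C^*$-algebra. Then $\sigma$ is injective on $\G$. We must show that $\pi\prec\sigma$.

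Fix a regular point $x$. For a clopen neighborhood $U$ of $x$, take $h\in\Rist(U)\setminus\{e\}$ and a unit vector $\xi_U$ in the range of $1-\sigma(h)$. Let $g\in\G$. For small $U$, the representation $\pi$ annihilates $(1-g)(1-h)$ if $g\in\G_x$, and it annihilates $(1-h)^*g(1-h)$ if $g\notin\G_x$. The same then holds for $\sigma$. So $\langle\sigma(g)\xi_U,\xi_U\rangle\to\one_{\G_x}(g)$, and $\la_{\G/\G_x}\prec\sigma$.

By amenability, $\la_{\G/\G_v}\prec\la_{\G/\G_x}$ for each vertex $v$ on the ray $x$. These are the representations on the levels of the tree, whose union is dense in $L^2(X)$. Hence $\pi\prec\sigma$.
\end{proof}

\section{Traces}\label{sec:traces}

A trace whose GNS representation weakly contains $\la_\G$ is not controlled by Theorem~\ref{thm:main}. However, finiteness of the von Neumann algebra allows us to apply Lemma~\ref{lem:pvm} directly. The use of the projections $P_U$ to study traces follows \cite{DM13}.

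\begin{theorem}\label{thm:traces}
Let $\G$ be the alternating full group of a minimal Cantor action $G\act X$.
\begin{enumerate}
\item[(i)] If $\tau$ is an extreme tracial state on $C^*(\G)$ other than the canonical trace, then its GNS representation is a germinal representation of some $X^{(n)}$.
\item[(ii)] Suppose that every $G$-invariant probability measure is concentrated on regular points. Then the non-canonical extreme tracial states are exactly
\[
g\mapsto\mu_1(X^g)\cdots\mu_n(X^g),
\]
where $n\geq0$ and the $\mu_i$ are ergodic $G$-invariant probability measures.
\end{enumerate}
\end{theorem}

\begin{proof}
(i). Let $\pi$ be the GNS representation of an extreme tracial state $\tau$. Then $M=\pi(\G)''$ is a finite factor, and we also write $\tau$ for its trace. Put $t(U)=\tau(P_U)$. If $U\cap U'\neq\emptyset$, then $P_U\wedge P_{U'}=P_{U\cup U'}$ by Lemma~\ref{lem:full}(ii), while $P_U\vee P_{U'}\leq P_{U\cap U'}$. Kaplansky's formula gives
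\begin{equation}\label{eq:sub}
t(U)-t(U\cup U')\leq t(U\cap U')-t(U').
\end{equation}

Let $U$ and $O$ be disjoint non-empty clopen sets, and let $d\geq1$. Take a tower with one level $W\subset O$ and further levels $W_1,\dots,W_{d+1}\subset U$. Put $U_j=W_1\cup\dots\cup W_j$. An element of $\G$ carries $U_j\cup W$ onto $U_{j+1}$. So \eqref{eq:sub}, with $U'=U_j\cup W$, yields
\[
t(U)-t(U\cup W)\leq t(U_j)-t(U_{j+1})\qquad(1\leq j\leq d).
\]
Summing over $j$, we get $t(U)-t(U\cup W)\leq1/d$. The projections $P_{U\cup W}$ and $P_UP_O$ are dominated by $P_U$, and their infimum is $P_{U\cup O}$. By Kaplansky's formula again, $0\leq\tau(P_UP_O-P_{U\cup O})\leq1/d$. Hence $P_UP_O=P_{U\cup O}$. This identity extends to arbitrary clopen sets by partitioning, and then to open sets by monotone limits.

Let $E$ be given by Lemma~\ref{lem:pvm}. The probability measure $\nu=\tau\circ E$ on $\Cl(X)$ is invariant, and it is ergodic because $M$ is a factor. So almost all closed sets have the same cardinality $n\in\{0,1,\dots,\infty\}$. If $n$ is finite, $\pi$ is a germinal representation of $X^{(n)}$. We show that $n=\infty$ forces $\tau$ to be canonical.

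Suppose that $n=\infty$ and $P_U\neq0$ for a non-empty clopen set $U$. Cover $X\setminus U$ by finitely many clopen sets, each of which is the first level of a tower of height $3$ with its other levels in $U$. For one of them, say $W$, the event that $C$ misses $U$ and $C\cap W$ is infinite has probability $2\delta>0$. Given $k$, partition $W$ into clopen sets so finely that
\[
B=\{C:C\text{ misses }U\text{ and meets at least }k\text{ parts}\}
\]
has measure at least $\delta$. Let $L$ be the finite abelian group generated by the $3$-cycles of the subtowers over the parts. For $C\in B$, the proportion of $h\in L$ with $hC\in B$ is at most $3^{-k}$. This proportion is constant on $L$-orbits, so the bound holds for every $C$. Integrating gives $\delta\leq3^{-k}$, which is absurd for large $k$.

Thus $P_U=0$ for every non-empty clopen $U$. The simple group $\G(U)$ contains every $\Alt(d)$, so its finite-dimensional unitary representations are trivial. Consequently $\pi(\G(U))''$ is of type $\mathrm{II}_1$. Given $g\neq e$, choose $U$ with $gU\cap U=\emptyset$, and matrix units $(a_{ij})$ of a unital copy of $M_d(\C)$ in $\pi(\G(U))''$. The matrix units $b_{ij}=\pi(g)a_{ij}\pi(g)^*$ commute with them. Therefore
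\[
|\tau(g)|=\Big|\sum_i\tau(a_{ii}\pi(g)a_{ii})\Big|=\Big|\tau\Big(\sum_ia_{ii}b_{ii}\pi(g)\Big)\Big|\leq\sum_i\tau(a_{ii}b_{ii})=\frac1d .
\]
As $d$ is arbitrary, $\tau$ is the canonical trace.

(ii). Let $\tau$ be extreme and non-canonical, with $n$ and $\nu$ as above. If $n=0$, then $\tau=1$, so let $n\geq1$. Pull $\nu$ back to a $\G$-invariant measure $\tilde\nu$ on the space of ordered $n$-tuples of distinct points, and let $Z=V_1\times\dots\times V_n$ for disjoint non-empty clopen sets $V_i$. By Lemma~\ref{lem:full}(i), $\tilde\nu|_Z$ is preserved by the partial action of $G^n$ on $Z$. Finitely many $G^n$-translates of $Z$ cover $X^n$, so $\tilde\nu|_Z$ extends to a finite $G^n$-invariant measure on $X^n$. This extension agrees with $\tilde\nu$ on tuples of distinct points, since the $\G$-translates of $Z$ cover them.

The ergodic $G^n$-invariant probability measures on $X^n$ are the products of ergodic $G$-invariant ones. These have no atoms, so the products are concentrated on tuples whose entries lie in different orbits. By ergodicity, $\nu$ is the image of a single product $\mu_1\times\dots\times\mu_n$. In particular, $\nu$-almost every $Q$ is regular.

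Let $g\in\G$. The set $\{Q:gQ\neq Q\}$ is a countable disjoint union of Borel sets $B$ with $gB\cap B=\emptyset$, and for these $\tau(\pi(g)E(B))=0$. By germinality,
\[
\tau(g)=\nu(\{Q:g\in\G_Q^0\})=\mu_1(X^g)\cdots\mu_n(X^g).
\]

Conversely, let $\nu$ be the image of a product of ergodic measures, and define the tracial state $\tau(g)=\nu(\{Q:gQ=Q\})$. The measure $\nu$ is $\G$-ergodic by Lemma~\ref{lem:full}(i). For any tracial state $\tau'$, we have $\tau'(P_U)=\lim_k\tau'((a^*a)^k)$, where $a$ is a probability measure with support $\G(U)$. So this quantity commutes with integration over $\tau'$. The $\G(U)$-orbit of $Q$ is a point if $Q\cap U=\emptyset$ and is infinite otherwise, whence $\tau(P_U)=\nu(\{Q:Q\cap U=\emptyset\})$.

Write $\tau$ as an integral of extreme tracial states. By the preceding paragraph, $\nu$ is the integral of the corresponding measures on $\Cl(X)$. By ergodicity, almost all of these equal $\nu$. By the first part of the proof, almost all of the extreme tracial states then equal $\tau$. So $\tau$ is extreme.
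\end{proof}

\begin{corollary}
If a minimal Cantor action has no invariant probability measure, then the trivial character and the canonical trace are the only extreme tracial states of its alternating full group.
\end{corollary}

\end{document}
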